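\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\bt}{\beta_{\mathrm t}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\renewcommand{\epsilon}{\varepsilon}

\title[The ABC model with unequal densities]
{On the phase diagram of the ABC model with unequal densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stationary state of the weakly asymmetric ABC dynamics on
a ring with arbitrary densities $r_A,r_B,r_C$. Unless the densities are
equal, the process is not reversible and its invariant measure is
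unknown. We prove that a phase transition occurs for all densities: the
homogeneous profile is typical for $\beta\le 2\pi\sqrt3$ and
exponentially unlikely for large $\beta$, even when it is a stable
solution of the hydrodynamic equations. As predicted by Clincy, Derrida
and Evans, the transition is of first order whenever
$\sum r_a^2<2\sum r_a^3$. On an open set containing the equal densities
it is of second order and takes place exactly at the threshold of linear
instability. If $\sum r_a^2\ge 1/2$, the mixing time at low temperature
is exponential in the size of the ring.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{ABC model} of Evans, Kafri, Koduvely and Mukamel \cite{EKKM}
is a standard example of long range order produced in one dimension by a
local stochastic dynamics. Each site of a ring with $N$ sites carries a
particle of type $A$, $B$ or $C$. The neighboring pairs $AB$, $BC$, $CA$
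are exchanged at rate $q\le1$ and the reversed pairs at rate $1/q$. We
consider the \emph{weakly asymmetric} regime $q=\exp\{-\beta/2N\}$ of
Clincy, Derrida and Evans \cite{CDE}. Its control parameters are the
inverse temperature $\beta$ and the conserved densities
$r=(r_A,r_B,r_C)$.

When $r$ equals $\bar r:=(\frac13,\frac13,\frac13)$ the process is
reversible with respect to a mean field Gibbs measure, which has a second
order transition at $\bc:=2\pi\sqrt3$ \cite{CDE}. Ayyer et al.\
\cite{Ay} classified the minimizers of the free energy. Bertini,
Cancrini and Posta \cite{BCP} deduced the law of large numbers for the
empirical density and showed that the transition is felt by the
relaxation time.

For $r\ne\bar r$ the stationary state is out of equilibrium and no
formula for it is available. What is believed about it comes from
simulations and from the hydrodynamic equations on the unit torus,
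\begin{equation}\label{hy}
\begin{split}
&\partial_t\rho_A+\beta\,[\rho_A(\rho_C-\rho_B)]'=\rho_A'',\\
&\partial_t\rho_B+\beta\,[\rho_B(\rho_A-\rho_C)]'=\rho_B'',\\
&\partial_t\rho_C+\beta\,[\rho_C(\rho_B-\rho_A)]'=\rho_C'',
\end{split}
\end{equation}
where primes denote space derivatives. Set
\begin{equation}\label{DL}
\Delta(r):=1-2\sum_a r_a^2,\qquad
\Lambda(r):=\sum_a r_a^2-2\sum_a r_a^3=\Delta(r)-6r_Ar_Br_C .
\end{equation}
The constant solution $r$ loses linear stability at
$\beta_*(r):=2\pi/\sqrt{\Delta(r)}$, where $\beta_*(r):=+\infty$ if
$\Delta(r)\le0$. From the bifurcation at $\beta_*(r)$, Clincy et al.\
predicted a continuous transition at that point for densities close to
$\bar r$, and a discontinuous one when $\Lambda(r)<0$. They left open
whether these predictions hold for the particle system. The same
expectation is recorded in \cite{BB,BCP}. Cohen and Mukamel \cite{CM}
later expressed the stationary solutions of \eqref{hy} through elliptic
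functions and found, beyond the line $\Lambda=0$, a range of $\beta$ in
which both a homogeneous and an ordered profile are locally stable.
Fluctuations near the transition are analyzed by fluctuating
hydrodynamics in \cite{BB,BDLW,GD}. Rigorous results on \eqref{hy} as a
scaling limit, and on the dynamical large deviations of multispecies
exclusion, can be found in \cite{CRW,GMO}. We are not aware of a proof
that, for some $r\neq\bar r$, the stationary measure has a phase
transition in $\beta$.

The hydrodynamic equations alone cannot settle this question. When
several profiles are stable, the stationary measure chooses among them
according to the cost of rare transitions. Freidlin--Wentzell theory
\cite{FW} has been carried out for particle systems whose hydrodynamic
equation has a unique attractor \cite{BG} or is a scalar
reaction--diffusion equation \cite{FLT}. For \eqref{hy} with
$r\ne\bar r$, however, we know neither the attractors nor a Lyapunov
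functional.

In this paper we prove that the transition occurs for every $r$, that it
is of first order in the whole region $\Lambda<0$, and that near
$\bar r$ it is of second order and located exactly at $\beta_*(r)$.
In place of a full Freidlin--Wentzell description we use a balance of
probability fluxes: a profile is atypical if it can reach some region
at a cost smaller than the cost of leaving that region.

The main work concerns large $\beta$, where the region is a neighborhood
of the profiles made of three pure domains. A particle of type $A$ going
around such a profile climbs a potential through the $B$ domain and
descends through the $C$ domain. If $r_B\ne r_C$ the two slopes do not
compensate, and this is why there is no free energy. We restore the
balance by weighting the free energy density differently in the three
domains. The resulting errors live where the minority species are scarce
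and are controlled by a Hardy inequality. This shows that the cost of
escaping diverges with $\beta$. In contrast, the three domains can be
built from the homogeneous profile at a cost bounded in $\beta$, by
following an explicit piecewise constant solution of \eqref{hy} with the
viscosity removed. That shocks violating the entropy condition have a
finite cost is familiar for scalar conservation laws, see \cite{BBMN}
and the work of Jensen and Varadhan cited there.

\section{Notation and results}

\subsection*{The ABC process}
Let $M$ be the antisymmetric matrix indexed by $\{A,B,C\}$ with
$M_{BA}=M_{CB}=M_{AC}=1$. For $\zeta\in\{A,B,C\}^{\bb Z_N}$ let
$\eta_a(x):=\ind\{\zeta(x)=a\}$ and let $\zeta^{x,x+1}$ be $\zeta$ with
the particles at $x$ and $x+1$ interchanged. The generator is
\begin{equation*}
L_N^\beta F(\zeta):=\sum_{x\in\bb Z_N}
\exp\Big\{\frac{\beta}{2N}M_{\zeta(x)\zeta(x+1)}\Big\}
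\big[F(\zeta^{x,x+1})-F(\zeta)\big].
\end{equation*}
Let $\Sigma$ be the simplex of probability vectors on $\{A,B,C\}$,
$\Sigma^\circ$ its interior, and $\Sigma_N$ the set of $r\in\Sigma^\circ$
such that $Nr$ has integer entries. For $r\in\Sigma_N$ the process is
irreducible on the configurations with $Nr_a$ particles of each type
$a$. We denote its invariant measure by $\nu_N^{\beta,r}$.

\subsection*{Empirical density and phases}
Let $\bb T:=\bb R/\bb Z$ and let $\mc M$ be the set of measurable
profiles $\rho\colon\bb T\to\Sigma$. We endow it with the $H^{-1}$
distance $d$, which induces the weak* topology and makes $\mc M$ compact.
We write $\mc M_r$ for the profiles with mean $r$, identify $r$ with the
constant profile, and set $\tau_s\rho:=\rho(\cdot-s)$. The
\emph{empirical density} $\pi_N\in\mc M$ equals $\eta(x)$ on
$[x/N,(x+1)/N)$.

For $\beta\ge0$ and $r\in\Sigma^\circ$ define
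\begin{equation}\label{I}
\mc I_{\beta,r}(\rho):=\sup_{\epsilon>0}\ \inf_{N,\tilde\beta,\tilde r}
\Big\{-\frac1N\log\nu_N^{\tilde\beta,\tilde r}
\big(d(\pi_N,\rho)<\epsilon\big)\Big\},
\end{equation}
where the infimum is over $N\ge1/\epsilon$, $\tilde\beta\ge0$ and
$\tilde r\in\Sigma_N$ with $|\tilde\beta-\beta|+|\tilde r-r|<\epsilon$.
By compactness, for every closed $\mc C\subset\mc M$ and every sequence
$(\beta_N,r_N)\to(\beta,r)$ with $r_N\in\Sigma_N$,
\begin{equation}\label{ub}
\varlimsup_{N\to\infty}\frac1N\log\nu_N^{\beta_N,r_N}(\pi_N\in\mc C)
\le-\inf_{\mc C}\mc I_{\beta,r},
\end{equation}
and $\mc I_{\beta,r}$ is the largest lower semicontinuous function with
this property for all sequences and subsequences. We call the elements of
\[
\mc Z_{\beta,r}:=\{\rho\in\mc M:\ \mc I_{\beta,r}(\rho)=0\}
\]
the \emph{phases}. They take the place of the minimizers of the free
energy: the empirical density lies in any neighborhood of
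$\mc Z_{\beta,r}$ up to an exponentially small probability.

\subsection*{The phase diagram}
Our first result is the existence of the transition.

\begin{theorem}\label{t:1}
Let $r\in\Sigma^\circ$.
\begin{itemize}
\item[(i)] If $\beta\le\bc$ then $\mc Z_{\beta,r}=\{r\}$.
\item[(ii)] If $\beta>\beta_*(r)$ then $\mc Z_{\beta,r}\ne\{r\}$.
\item[(iii)] If $r\ne\bar r$ then
$\lim_{\beta\to\infty}\mc I_{\beta,r}(r)=+\infty$. If $r=\bar r$ then
$\mc I_{\beta,r}(r)>0$ for every $\beta>\bc$.
\end{itemize}
\end{theorem}

In particular, for every $r$ and all large $\beta$ a neighborhood of the
homogeneous profile has exponentially small probability. The
\emph{transition point}
\[
\bt(r):=\inf\big\{\beta:\ \mc Z_{\beta,r}\ne\{r\}\big\}
\]
is therefore finite, and $\bc\le\bt(r)\le\beta_*(r)$. The phases depend
upper semicontinuously on $\beta$ (Lemma~\ref{l:Z}), so that $r$ is a
phase at $\bt(r)$. As in equilibrium, we call the transition of
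\emph{first order} if a nonconstant phase coexists with $r$ at $\bt(r)$.
Otherwise it is of \emph{second order}, and all phases converge to $r$ as
$\beta\downarrow\bt(r)$.

\begin{theorem}\label{t:2}$~$
\begin{itemize}
\item[(i)] If $\Lambda(r)<0$, or if $\bt(r)<\beta_*(r)$, the transition
is of first order.
\item[(ii)] The set $\mc R$ of densities for which $\Lambda(r)>0$ and the
transition is of second order is open and contains $\bar r$. If
$r\in\mc R$, then $\mc Z_{\beta,r}=\{r\}$ if and only if
$\beta\le\beta_*(r)$. For $\beta>\beta_*(r)$ close enough to
$\beta_*(r)$ there is a stationary solution $\rho^*$ of \eqref{hy} such
that $\mc Z_{\beta,r}=\{\tau_s\rho^*:s\in\bb T\}$, the law of $\pi_N$
converges to $\int_0^1\!ds\,\delta_{\tau_s\rho^*}$, and
\begin{equation}\label{amp}
\|\rho^*-r\|_{L^2}^2\sim\frac{\Delta(r)^2}{\Lambda(r)}\,
\frac{\beta-\beta_*(r)}{\beta_*(r)}
\qquad\text{as }\beta\downarrow\beta_*(r).
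\end{equation}
\item[(iii)] For each $\bar\beta<\infty$ there is a neighborhood of
$\bar r$ in which $r\notin\mc Z_{\beta,r}$ for all
$\beta\in(\beta_*(r),\bar\beta]$.
\end{itemize}
\end{theorem}

Formula \eqref{amp} agrees with the amplitude computed in
\cite[Eqs.~(39)--(42)]{CDE}. The last result describes the first order
regime directly in terms of the finite system.

\begin{theorem}\label{t:3}
The pairs $(\beta,r)$ with $\beta<\beta_*(r)$ and
$r\notin\mc Z_{\beta,r}$ form an open set which, for each $r$ with
$\sum_ar_a^2\ge1/2$, contains $(\beta,r)$ for all large $\beta$. Fix such
a pair and let $r_N\to r$, $r_N\in\Sigma_N$.
\begin{itemize}
\item[(i)] There is $c>0$ such that, for large $N$, the total variation
mixing time of the process with parameters $(\beta,r_N)$ exceeds
$e^{cN}$.
\item[(ii)] There are $\delta>0$ and $\beta_N\in[0,\beta]$ such that, for
every $\epsilon\in(0,\delta)$,
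\[
\lim_{N\to\infty}\nu_N^{\beta_N,r_N}\big(d(\pi_N,r)<\epsilon\big)
=\lim_{N\to\infty}\nu_N^{\beta_N,r_N}\big(d(\pi_N,r)>\delta\big)=\frac12 .
\]
\end{itemize}
\end{theorem}

Some parts of the expected picture are not proven here. We do not show
that $\mc R$ is the whole region $\Lambda>0$. We do not compute $\bt(r)$
in the first order region, and we obtain the strict inequality
$\bt(r)<\beta_*(r)$ only on a neighborhood of $\{\Delta\le0\}$. Finally,
for large $\beta$ we prove that the profiles with three pure domains
trap the process for a time $e^{KN}$ with $K$ arbitrarily large
(Proposition~\ref{p:trap} and Lemma~\ref{l:flux}), but not that every
phase is close to one of them.

\section{The stationary measure and the hydrodynamic flow}

From now on the process is speeded up by $N^2$. We write $\bb P_\zeta$
for its law started from $\zeta$ and $\pi_t$ for the empirical density
at time $t$.

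\subsection*{Paths and their cost}
Set $f_a(\rho):=\rho_a(M\rho)_a$, so that \eqref{hy} reads
$\partial_t\rho+\beta f(\rho)'=\rho''$, and note that $|f_a|\le\rho_a$.
Let $\chi(\rho):=\mathrm{diag}(\rho)-\rho\otimes\rho$. A \emph{path} is
an element $\rho$ of $C([0,T];\mc M)$ together with a function $\xi$,
$\sum_a\xi_a=0$, such that in the sense of distributions
\begin{equation}\label{path}
\partial_t\rho+j'=0,\qquad j=-\rho'+\beta f(\rho)+\xi,
\end{equation}
and whose \emph{cost}
\[
\mc A:=\frac14\int_0^T\!\!\int\sum_a\frac{\xi_a^2}{\rho_a}
\]
is finite; here $0/0=0$. A path is \emph{regular} if $\xi=2\chi(\rho)E$
for a bounded field $E(t,x)\in\bb R^3$ which is continuous except for
finitely many jumps in time. In this case
$\mc A=\iint E\cdot\chi(\rho)E$. The following estimates are proven in
Appendix~\ref{s:a}.

\begin{proposition}\label{p:ld}
Let $N\to\infty$ along any subsequence and let $\beta_N\to\beta$.
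\begin{itemize}
\item[(i)] Let $\bb P_N$ be the law of the process with any initial
distribution and let $G_N$ be events with
$\varliminf\frac1N\log\bb P_N(G_N)\ge-K$. The laws of $(\pi_t)_{t\le T}$
under $\bb P_N(\,\cdot\,|G_N)$ are tight, and their limit points are
concentrated on paths of cost at most $K$.
\item[(ii)] Let $\rho$ be a regular path of cost $\mc A$ and $\mc O$ a
neighborhood of $\rho_T$. If $\pi_N(\zeta_N)\to\rho_0$, then
$\varliminf\frac1N\log\bb P_{\zeta_N}(\pi_T\in\mc O)\ge-\mc A$.
\end{itemize}
\end{proposition}

We use some standard facts on parabolic equations. Since \eqref{path}
is a heat equation with a source in $L^2(H^{-1})$, every path lies in
$L^2(H^1)$ and has $\partial_t\rho\in L^2(H^{-1})$. The $L^2$ estimate
for the difference of two paths and Gronwall's lemma show that a regular
path is determined by $\rho_0$ and $E$. The paths of zero cost, which
exist by item (i) with $K=0$, thus define a semiflow $S_t$ on $\mc M$
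preserving each $\mc M_r$. The same estimate gives, for every path,
\begin{equation}\label{gr}
\|\rho_T-S_T\rho_0\|_{L^2}^2\le C(\beta,T)\,\mc A .
\end{equation}
By Duhamel's formula, for $t>0$ and every $k$ the map
$(\beta,\rho)\mapsto S_t\rho$ is continuous with values in
$C^k(\bb T)$; we refer to this as \emph{smoothing}. By the strong maximum
principle, $S_t\rho$ takes values in $\Sigma^\circ$ if $t>0$,
$\rho\in\mc M_r$ and $r\in\Sigma^\circ$.

\subsection*{General properties of the phases}
By \eqref{I}, for each $\rho$ there are a subsequence of $N$, parameters
$(\beta_N,r_N)\to(\beta,r)$ and radii $\epsilon_N\to0$ such that the
balls $B_N:=\{d(\cdot,\rho)<\epsilon_N\}$ satisfy
\begin{equation}\label{real}
-\frac1N\log\nu_N^{\beta_N,r_N}(\pi_N\in B_N)\longrightarrow
\mc I_{\beta,r}(\rho).
\end{equation}

\begin{lemma}\label{l:Z}$~$
\begin{itemize}
\item[(i)] $\mc I_{\beta,r}(\rho)$ is lower semicontinuous in
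$(\beta,r,\rho)$. The set $\mc Z_{\beta,r}$ is a nonempty, compact,
translation invariant subset of $\mc M_r$. Each of its neighborhoods
contains $\mc Z_{\tilde\beta,\tilde r}$ for $(\tilde\beta,\tilde r)$
close to $(\beta,r)$.
\item[(ii)] Along a regular path,
$\mc I_{\beta,r}(\rho_T)\le\mc I_{\beta,r}(\rho_0)+\mc A$.
\item[(iii)] $S_t\mc Z_{\beta,r}=\mc Z_{\beta,r}$ for all $t\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) follows from \eqref{I}, \eqref{ub}, the compactness of $\mc M$
and the translation invariance of $\nu_N^{\beta,r}$. For (ii), choose
\eqref{real} for $\rho_0$ and use stationarity together with
Proposition~\ref{p:ld}(ii). The case $E=0$ gives
$S_t\mc Z_{\beta,r}\subset\mc Z_{\beta,r}$. Conversely, let
$\rho\in\mc Z_{\beta,r}$, choose \eqref{real} for $\rho$, and condition
the stationary process on $\{\pi_t\in B_N\}$. By
Proposition~\ref{p:ld}(i) with $K=0$, a limit law is concentrated on
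solutions of \eqref{hy} ending at $\rho$. By \eqref{ub}, their initial
data belong to $\mc Z_{\beta,r}$.
\end{proof}

\subsection*{Traps}
Fix $(\beta,r)$ and a continuous $\Psi\colon\mc M\to\bb R$. We call
$\{\Psi\le\ell\}$ a \emph{trap} of depth $K>0$ and period $T$ if every
path in $\mc M_r$ with $\Psi(\rho_0)\le\ell$ and cost at most $K$ on
$[0,T]$ satisfies $\Psi(\rho_T)<\ell$. By \eqref{gr} and compactness, if
$S_T$ maps $\{\Psi\le\ell\}\cap\mc M_r$ into $\{\Psi<\ell\}$, then
$\{\Psi\le\ell\}$ is a trap of some positive depth.

\begin{lemma}\label{l:flux}
Let $\{\Psi\le\ell\}$ be a trap of depth $K$ and period $T$.
\begin{itemize}
\item[(i)] If $(\beta_N,r_N)\to(\beta,r)$ and $N$ is large, then
$\bb P_\zeta(\Psi(\pi_T)>\ell)\le e^{-KN}$ for every $\zeta$ with
densities $r_N$ and $\Psi(\pi_N(\zeta))\le\ell$.
\item[(ii)] If a regular path of cost $\mc A$ satisfies
$\Psi(\rho_0)>\ell>\Psi(\rho_{nT})$ for some integer $n$, then
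$\mc I_{\beta,r}(\rho_0)\ge K-\mc A$.
\end{itemize}
\end{lemma}

\begin{proof}
If (i) failed along a subsequence, Proposition~\ref{p:ld}(i) would give a
path of cost at most $K$ with $\Psi(\rho_0)\le\ell\le\Psi(\rho_T)$. For
(ii), choose \eqref{real} for $\rho_0$, let $\bb P$ be the law of the
stationary process, and set $\Psi_t:=\Psi(\pi_t)$. By
Proposition~\ref{p:ld}(ii), stationarity and item (i),
\begin{align*}
\bb P(\pi_0\in B_N)\,e^{-(\mc A+o(1))N}
&\le\bb P(\Psi_0>\ell,\ \Psi_{nT}\le\ell)
\le n\,\bb P(\Psi_0>\ell,\ \Psi_T\le\ell)\\
&=n\,\bb P(\Psi_0\le\ell,\ \Psi_T>\ell)\le n\,e^{-KN}.\qedhere
\end{align*}
\end{proof}

An \emph{outgoing orbit} is a solution $(\rho_t)_{t\in\bb R}$ of
\eqref{hy}, not identically equal to $r$, which converges to $r$ in $C^1$
as $t\to-\infty$.

\begin{lemma}\label{l:out}
If there is an outgoing orbit, then $\mc Z_{\beta,r}\ne\{r\}$. If moreover
it meets $\{\Psi<\ell\}$, where $\{\Psi\le\ell\}$ is a trap and
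$\Psi(r)>\ell$, then $r\notin\mc Z_{\beta,r}$.
\end{lemma}

\begin{proof}
Fix a point $\rho_{t_0}$ of the orbit and let $t$ be large. Stay at $r$
for an arbitrary time, interpolate linearly from $r$ to $\rho_{-t}$ in
unit time, and then follow the orbit up to $\rho_{t_0}$. During the
interpolation we take $j=\beta f(r)-g$, where $g$ is the primitive of
$\rho_{-t}-r$ with zero mean. Then $\xi=O(\|\rho_{-t}-r\|_{C^1})$ and the
path is regular, with $E_a=\xi_a/2\rho_a$. Its cost vanishes as
$t\to\infty$ and its duration can be any large number. The claims follow
from Lemma~\ref{l:Z}(ii) and Lemma~\ref{l:flux}(ii).
\end{proof}

\section{Stability of the homogeneous profile}

\subsection*{High temperature}
Let $\mc S(\rho):=\int\sum_a\rho_a\log\rho_a$. Along smooth positive
solutions of \eqref{hy},
\begin{equation}\label{dS}
\frac{d}{dt}\mc S=-\int\sum_a\frac{(\rho_a')^2}{\rho_a}
+\beta\int\rho'\cdot M\rho .
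\end{equation}
The last integral is a multiple of the area enclosed by the curve $\rho$,
and we bound it by an isoperimetric inequality.

\begin{lemma}\label{l:iso}
If $\rho\colon\bb T\to\Sigma^\circ$ is smooth and nonconstant, then
\[
\bc\,\Big|\int\rho'\cdot M\rho\,\Big|<\int\sum_a\frac{(\rho_a')^2}{\rho_a}.
\]
\end{lemma}

\begin{proof}
The integral on the left is that of the form
$\varpi=\sum_a(M\rho)_a\,d\rho_a$ along $\rho$, and on $\Sigma$ we have
$d\varpi=6\,d\rho_A\wedge d\rho_B$. The point $\psi:=(\sqrt{\rho_a})_a$
ranges over an octant of the unit sphere. Let $p$ be its projection on
the plane orthogonal to $n:=(1,1,1)/\sqrt3$. In terms of the spherical
area $dS$,
\[
d\varpi=24\,\psi_A\psi_B\psi_C\,dS,\qquad dp=(n\cdot\psi)\,dS,\qquad
\psi_A\psi_B\psi_C\le3^{-3/2}(n\cdot\psi)^3 .
\]
Hence the density of $d\varpi$ with respect to $dp$ is at most
$\frac8{\sqrt3}(1-|p|^2)$. Let $k(p)$ be the winding number of the
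projected curve around $p$ and $L$ its length. The isoperimetric
inequality of \cite{BP} states that $4\pi\int k^2\,dp\le L^2$. By Stokes'
formula, and since $|k|\le k^2$,
\[
\Big|\int\rho'\cdot M\rho\Big|\le\frac8{\sqrt3}\int(1-|p|^2)\,|k|\,dp
<\frac{2L^2}{\pi\sqrt3}\le\frac{2}{\pi\sqrt3}\int|\psi'|^2
=\frac1{\bc}\int\sum_a\frac{(\rho_a')^2}{\rho_a}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}, item (i)]
By Lemma~\ref{l:Z}(iii) and smoothing, $\mc Z_{\beta,r}$ is a compact set
of smooth positive profiles in $C^1$. Let $\rho$ maximize $\mc S$ on it
and write $\rho=S_1\tilde\rho$ with $\tilde\rho\in\mc Z_{\beta,r}$. By
\eqref{dS} and Lemma~\ref{l:iso}, $\mc S$ decreases strictly along the
flow as long as the profile is nonconstant. Since
$\mc S(\tilde\rho)\le\mc S(\rho)$, we get $\rho=r$. As $r$ is the unique
minimizer of $\mc S$ on $\mc M_r$, the claim follows.
\end{proof}

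\subsection*{Linear stability}
We use on $\Sigma$ the coordinate
$z:=\rho_A+e^{2\pi i/3}\rho_B+e^{4\pi i/3}\rho_C$, in which \eqref{hy}
becomes
\begin{equation}\label{z}
\partial_tz=z''-\frac{i\beta}{\sqrt3}\,\big(z-\bar z^2\big)' .
\end{equation}
If $z_0$ is the coordinate of $r$, then
$27r_Ar_Br_C=1-3|z_0|^2+2\re z_0^3$ and
\begin{equation}\label{zDL}
3\Delta(r)=1-4|z_0|^2,\qquad 9\Lambda(r)=1-6|z_0|^2-4\re z_0^3 .
\end{equation}
The differential of $f$ at $r$ is the map
$u\mapsto\frac i{\sqrt3}(u-2\bar z_0\bar u)$ of the plane, which has zero
trace and determinant $\Delta(r)$. On functions of zero mean, the
linearization of \eqref{hy} at $r$ thus has the eigenvalues
\begin{equation}\label{ev}
-4\pi^2n^2\pm2\pi n\beta\sqrt{\Delta(r)},\qquad n\ge1,
\end{equation}
the root being imaginary when $\Delta(r)<0$. We regard \eqref{hy} as a
semilinear parabolic equation in $H^1$, for which the principle of
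linearized stability and the invariant manifold theorems hold
\cite[Ch.~5, 6]{He}.

\begin{proof}[Proof of Theorem~\ref{t:1}, item (ii)]
For $\beta>\beta_*(r)$ one of the eigenvalues \eqref{ev} is positive. The
unstable manifold theorem and smoothing give an outgoing orbit, and
Lemma~\ref{l:out} applies.
\end{proof}

\begin{lemma}\label{l:gap}
Let $\mc K$ be a compact set of pairs $(\beta,r)$ with
$\beta<\beta_*(r)$. There is $\delta>0$ such that, for
$(\beta,r)\in\mc K$, the sets $\{d(\cdot,r)\le\ell\}$ with
$0<\ell\le\delta$ are traps, and no $\rho\in\mc Z_{\beta,r}$ satisfies
$0<d(\rho,r)\le\delta$.
\end{lemma}

\begin{proof}
By \eqref{ev}, $r$ is exponentially stable in $H^1$, uniformly on
$\mc K$. By smoothing there is then $\delta$ such that $S_t\rho\to r$
uniformly on $\{\rho\in\mc M_r:d(\rho,r)\le\delta\}$. This gives the
first claim. For the second, apply Lemma~\ref{l:flux}(ii) with
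$\ell<d(\rho,r)$ and $\mc A=0$.
\end{proof}

\subsection*{Equal densities}
For a profile $\rho$ with $\sqrt{\rho_a}\in H^1$, define the velocities
and the dissipation by
\begin{equation}\label{D}
v_a:=\beta(M\rho)_a-\frac{\rho_a'}{\rho_a},\qquad
D(\rho):=\int\sum_a\rho_av_a^2 .
\end{equation}
The current in \eqref{path} is $j_a=\rho_av_a+\xi_a$.

\begin{proof}[Proof of Theorem~\ref{t:1}, item (iii), for $r=\bar r$]
On $\mc M_{\bar r}$ consider the free energy
$\mc F:=\mc S-\frac\beta2\int g'\cdot Mg$, where $g$ is a primitive of
$\rho-\bar r$. Since $M\bar r=0$, we have $\frac d{dt}\mc F=-D$ along the
flow. The positive profiles with $D=0$ solve $\rho'=\beta f(\rho)$, so the
nonconstant ones run along a level curve of $\rho_A\rho_B\rho_C$. The
period is an analytic function of the level, unbounded as the level tends
to zero. Hence, up to translations, there are at most countably many such
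profiles (see \cite{Ay} for their classification).

For $\beta>\bc=\beta_*(\bar r)$ there is an outgoing orbit, and on it
$\mc F$ takes a value $\ell_0<\mc F(\bar r)$. Choose
$\ell\in(\ell_0,\mc F(\bar r))$ which is not the free energy of a
positive profile with $D=0$. Let $\Psi$ be a continuous extension to
$\mc M$ of $\mc F\circ S_1$. Then $S_1$ maps
$\{\Psi\le\ell\}\cap\mc M_{\bar r}$ into $\{\Psi<\ell\}$, and
Lemma~\ref{l:out} gives $\bar r\notin\mc Z_{\beta,\bar r}$.
\end{proof}

\section{The low temperature regime}

In this section $r$ is fixed and the constants $c,C,C_0,C_1$ depend only
on $r$. Let $I_A,I_B,I_C$ be consecutive arcs of $\bb T$ of lengths
$r_A,r_B,r_C$ and let $\sigma:=(\ind_{I_a})_a$ be the segregated profile.
We measure the distance from $\sigma$ and from its translates by the
continuous functions
\[
\Phi_0(\rho):=\sum_a\int\rho_a(x)\dist(x,I_a)\,dx,\qquad
\Phi(\rho):=\min_{s\in\bb T}\Phi_0(\tau_s\rho).
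\]

\begin{proposition}\label{p:trap}
For each $K>0$ there is $\ell\ge1$ such that, for all large $\beta$, the
set $\{\beta\Phi\le\ell\}$ is a trap of depth $K$ and period $1$.
\end{proposition}

\begin{proposition}\label{p:nuc}
If $r\ne\bar r$ there is $K_0<\infty$ such that, for all large $\beta$,
some regular path of cost at most $K_0$ satisfies $\rho_0=r$ and
$\beta\Phi(\rho_1)<1$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:1}, item (iii), for $r\ne\bar r$]
Fix $K$. Since $\Phi(r)>0$, for large $\beta$ the two propositions and
Lemma~\ref{l:flux}(ii) give $\mc I_{\beta,r}(r)\ge K-K_0$.
\end{proof}

\subsection*{A Hardy inequality}
For $\rho\in\mc M_r$ set $u:=\rho-\sigma$, and let $m:=1-\sigma\cdot\rho$
be the density of the two minority species. The integral of $m$ over the
points at distance at least $h$ from the endpoints of the arcs $I_a$ is
at most $\Phi_0/h$. Choosing $h=\sqrt{\Phi_0}$,
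\begin{equation}\label{L1}
\|u\|_{L^1}\le C\sqrt{\Phi_0}.
\end{equation}
We let $\mc B$ be the union of the middle thirds of the arcs $I_a$. We
let $J_{AB}$ be the arc from the midpoint of $I_A$ to that of $I_B$, and
define $J_{BC}$, $J_{CA}$ likewise. The equations are invariant under
cyclic permutations of the species, and under the reflection
$x\mapsto-x$ combined with the exchange of two species. The words ``by
symmetry'' refer to these maps.

\begin{lemma}\label{l:har}
Assume that $D(\rho)<\infty$ and that, for some $\Gamma\ge0$ and
$\delta>0$,
\[
\int_y^x(M\rho)_a\le\frac\Gamma\beta-\delta(x-y)
\qquad\text{whenever }x_0\le y\le x\le x_1 .
\]
Then, for $x_*\in[x_0,x_1]$,
\[
\int_{x_*}^{x_1}\rho_a\le2e^\Gamma\Big\{
\frac{e^{-\delta\beta(x_*-x_0)}}{\delta\beta}
+\frac{D(\rho)}{\delta^2\beta^2}\Big\}.
\]
\end{lemma}

\begin{proof}
The function $\psi:=\sqrt{\rho_a}\le1$ solves
$\psi'=\frac\beta2(M\rho)_a\psi+h$ with $\|h\|_{L^2}^2\le D/4$. Hence
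\[
\psi(x)\le e^{\Gamma/2}\Big\{e^{-\delta\beta(x-x_0)/2}
+\int_{x_0}^xe^{-\delta\beta(x-y)/2}\,|h(y)|\,dy\Big\},
\]
and the claim follows from Young's inequality for convolutions.
\end{proof}

Suppose that $\beta\Phi_0\le R$. On the middle two thirds of $I_B$ we have
$(M\rho)_A\le-1+2m$, and the integral of $m$ there is at most $CR/\beta$.
Lemma~\ref{l:har} applies with $a=A$, $\delta=1$ and $\Gamma=CR$. By
symmetry we obtain, for $\beta\ge1$,
\begin{equation}\label{bulk}
\int_{\mc B}m\le Ce^{CR}\big(\beta^{-2}D+e^{-c\beta}\big).
\end{equation}

\subsection*{A weighted free energy}
The next lemma replaces the energy inequality of the reversible case.
It is essential that $C_0$ does not depend on $R$.

\begin{lemma}\label{l:en}
There is $C_0\ge1$ with the following property. Given $R$, let $\beta$ be
large enough. If $T\le1$ and a path in $\mc M_r$ satisfies
$\beta\Phi_0(\rho_t)\le R$ on $[0,T]$, then
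\[
\beta\Phi_0(\rho_T)+\int_0^TD(\rho_t)\,dt
\le C_0\big[\beta\Phi_0(\rho_0)+\mc A+1\big].
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the functional.} Choose a smooth $\vartheta\ge0$, supported
in $\mc B$ and positive at the midpoints of the arcs $I_a$, such that the
weight $\theta:=1+\vartheta$ satisfies
\[
\int_{I_A}\theta=\int_{I_B}\theta=\int_{I_C}\theta=1 .
\]
Then $\int\vartheta=2$ and $\int\theta M\sigma=M(1,1,1)=0$. There is
therefore a periodic $U$ with $U'=-\theta M\sigma$ and $U_a=0$ on $I_a$.
Since $U_A'=\theta$ on $I_B$ and $U_A'=-\theta$ on $I_C$, by symmetry
\begin{equation}\label{U}
\dist(x,I_a)\le U_a(x)\le C\dist(x,I_a).
\end{equation}
Let $g$ be the periodic primitive of $u$ with $\int\vartheta g=0$ and set
$\|g\|_\vartheta^2:=\int\vartheta|g|^2$. Note that $\sum_ag_a=0$ and, by
\eqref{L1}, $\|g\|_\infty\le C\sqrt{\Phi_0}$. For a constant $L$ to be
chosen, define
\[
\mc E:=\int\rho\cdot U-\frac12\int\theta\,u\cdot Mg+L\|g\|_\vartheta^2,
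\qquad
V:=\int\theta\sum_a\rho_a\log\rho_a+\beta\,\mc E .
\]

\smallskip\noindent\emph{Step 2: coercivity.} On $J_{AB}$ we have
$g_C'=\rho_C$ and $\int_{J_{AB}}\rho_C\le C\Phi_0$. As $\vartheta$ has
positive mass on this arc,
$|g_C|\le C(\Phi_0+\|g\|_\vartheta)$ there. From
$u\cdot Mg=3(u_Ag_C-u_Cg_A)$, \eqref{L1} and symmetry we get
\[
\Big|\int\theta\,u\cdot Mg\Big|
\le C\sqrt{\Phi_0}\,\big(\Phi_0+\|g\|_\vartheta\big).
\]
By \eqref{U} we can thus fix $L=L(r)$ so that
$\frac12\Phi_0\le\mc E\le C\Phi_0$ whenever $\Phi_0$ is small. For
$\beta\Phi_0\le R$ and $\beta$ large, it follows that
\begin{equation}\label{coer}
\tfrac12\beta\Phi_0-C\le V\le C\beta\Phi_0 .
\end{equation}

\smallskip\noindent\emph{Step 3: the time derivative.} The chain rule
holds along a path for the regularized entropy
$\int\theta\sum_a(\rho_a+\epsilon)\log(\rho_a+\epsilon)$. Used first with
$\theta$ replaced by $1$, together with Schwarz's inequality, it bounds
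$\iint\sum_a(\rho_a')^2/(\rho_a+\epsilon)$ uniformly in $\epsilon$. Hence
$\sum_a(\rho_a')^2/\rho_a$ and $\sum_aj_a^2/\rho_a$ are integrable, and by
dominated convergence
\[
\frac d{dt}\int\theta\sum_a\rho_a\log\rho_a
=\int\sum_aj_a\Big(\theta\,\frac{\rho_a'}{\rho_a}+\theta'\log\rho_a\Big).
\]
Next, $\partial_tg=-j+\frac12\int\vartheta j$. By the antisymmetry of
$M$,
\[
\frac d{dt}\,\frac12\int\theta\,u\cdot Mg
=-\int\partial_tg\cdot\Big(\theta Mu+\frac12\theta'Mg\Big).
\]
Using $\int\theta Mu=-\int\theta'Mg$ and $\int\vartheta g=0$ we find
\[
\frac{d\mc E}{dt}=-\int j\cdot(\theta M\rho+Y),\qquad
Y:=\frac12\theta'Mg+\frac\vartheta4\int\theta'Mg+2L\vartheta g .
\]
Recalling \eqref{D}, we conclude that
\begin{equation}\label{dV}
\frac{dV}{dt}=-\int\theta\,j\cdot v
+\int\theta'\sum_aj_a\log\rho_a-\beta\int j\cdot Y .
\end{equation}

\smallskip\noindent\emph{Step 4: the error terms.} Let
$X:=\int\sum_a\xi_a^2/\rho_a$, so that
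$\int\sum_aj_a^2/\rho_a\le2(D+X)$. Since $\theta\ge1$, the first term in
\eqref{dV} is at most $-D+C\sqrt{DX}$. The other two integrands are
supported in $\mc B$, and $\beta^2|Y|^2\le CR\beta$. As $\sum_aj_a=0$, we
may express $j\cdot Y$ through the currents of the two minority species
only. Moreover $y\log^2y\le(1-y)^2$ and
$y\log^2y\le\beta y+\beta e^{-\sqrt\beta}$ for $y\in[0,1]$ and
$\beta\ge4$; we use the first bound for the majority species and the
second for the others. By Schwarz's inequality the last two terms in
\eqref{dV} are bounded by
\[
C\sqrt{D+X}\,\Big\{(1+R)\,\beta\int_{\mc B}m
+\beta e^{-\sqrt\beta}\Big\}^{1/2}.
\]
By \eqref{bulk}, the expression in braces is at most
$\epsilon_\beta(D+1)$, where $\epsilon_\beta\to0$ as $\beta\to\infty$
with $R$ fixed. For large $\beta$ we thus have
$dV/dt\le-\frac12D+C(X+1)$. Integrating in time and using \eqref{coer}
completes the proof.
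\end{proof}

We next show that a profile with bounded dissipation has sharp
interfaces, again with a constant independent of $R$.

\begin{lemma}\label{l:sharp}
There is $C_1\ge1$ with the following property. Given $R$, let $\beta$ be
large enough. If $\rho\in\mc M_r$ satisfies $\beta\Phi_0(\rho)\le R$ and
$D(\rho)\le R$, then $\beta\Phi(\rho)\le C_1$.
\end{lemma}

\begin{proof}
Take $\beta_n\to\infty$, profiles $\rho^n$ as in the statement and points
$x_n\in J_{AB}$. The rescaled profiles
$\tilde\rho^n(y):=\rho^n(x_n+y/\beta_n)$ satisfy
$\int|(\tilde\rho^n)'-f(\tilde\rho^n)|^2dy\le R/\beta_n$ over a period.
Along a subsequence they converge locally uniformly to a solution of
$\tilde\rho'=f(\tilde\rho)$ on $\bb R$. Since $J_{AB}$ is at positive
distance from $I_C$, we have $\int_{\bb R}\tilde\rho_C\le CR$.

We claim that $\tilde\rho_C\equiv0$. Each component of $\tilde\rho$ is
either positive or identically zero, and their product is constant. This
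constant is zero because $\tilde\rho_C$ is integrable. If
$\tilde\rho_C>0$, then one of the other components vanishes. In that case
$\tilde\rho_C$ solves a logistic equation and tends to $1$ at one end,
which is impossible. This proves the claim, and consequently
$\tilde\rho_B'=\tilde\rho_B(1-\tilde\rho_B)$.

Therefore, for large $\beta$ and every $x\in J_{AB}$, the function
$y\mapsto\rho(x+y/\beta)$ is uniformly close on $[-1,1]$ to such a
logistic solution. By \eqref{L1} there is $x_{AB}\in J_{AB}$ with
$\rho_B(x_{AB})=1/2$. As $e/(1+e)>0.7$, we get
$\rho_B(x_{AB}+1/\beta)\ge0.7$. Similarly, $\rho_B(x)\ge0.7$ at a point
$x\in J_{AB}$ implies $\rho_B\ge2/3$ on $[x,x+1/\beta]$ and
$\rho_B(x+1/\beta)\ge0.7$. By induction, $\rho_B\ge2/3$ in $J_{AB}$ to the
right of $x_{AB}+1/\beta$. In the same way $\rho_A\ge2/3$ in $J_{AB}$ to
the left of $x_{AB}-1/\beta$.

By symmetry we obtain three points which cut $\bb T$ into consecutive
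arcs $\tilde I_A,\tilde I_B,\tilde I_C$, such that $\rho_a\ge2/3$ on
$\tilde I_a$ except within $1/\beta$ of its endpoints. Lemma~\ref{l:har}
now applies to the species $A$ on the whole of $\tilde I_B$, with
$\delta=1/3$ and $\Gamma=3$. For $\beta\ge R$ it gives
$\int_{\tilde I_B}\rho_A\le C/\beta$. By symmetry, $\rho$ is within
$C/\beta$ of $(\ind_{\tilde I_a})_a$ in $L^1$. In particular the length of
$\tilde I_a$ is within $C/\beta$ of $r_a$. Hence
$\|\rho-\tau_s\sigma\|_{L^1}\le C/\beta$ for some $s$, which implies the
statement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:trap}]
Set $\ell:=C_0(C_1+K+2)$ and $R:=2C_0(\ell+K+1)$, and let $\beta$ be
large. Consider a path on $[0,1]$ of cost at most $K$ with
$\beta\Phi(\rho_0)\le\ell$. After a translation,
$\beta\Phi_0(\rho_0)\le\ell$. By Lemma~\ref{l:en} and continuity,
$\beta\Phi_0(\rho_t)$ never reaches $R$, and $\int_0^1D\,dt\le R$. At some
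time $t_0$ we thus have $D(\rho_{t_0})\le R$, and Lemma~\ref{l:sharp} gives
$\beta\Phi(\rho_{t_0})\le C_1\le\ell$. Translate again and repeat the
argument on $[t_0,1]$. Lemma~\ref{l:en} now yields
$\beta\Phi(\rho_1)\le C_0(C_1+K+1)<\ell$.
\end{proof}

\subsection*{Building the three domains}
We first solve the problem without viscosity.

\begin{lemma}\label{l:shock}
If $r\ne\bar r$, there is a weak solution $\rho^0$ of
$\partial_t\rho^0+f(\rho^0)'=0$ on a finite interval $[0,T_0]$, with
values in $\Sigma$, which joins $r$ to a translate of $\sigma$ and is at
each time piecewise constant with at most five jumps.
\end{lemma}

\begin{proof}
A jump between two states may travel at speed $\lambda$ if the difference
of the fluxes is $\lambda$ times the difference of the states. No entropy
condition is imposed. We denote the pure states by $A,B,C$. Their flux is
zero, so jumps between them are at rest.

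After a cyclic relabeling, $3r_A-1$ is nonzero and neither $3r_B-1$ nor
$3r_C-1$ has its sign. Let $\mu:=(y,1-y,0)$. The jumps $A|\mu$ and $\mu|B$
have speeds $y$ and $y-1$. A jump between $r$ and $\mu$ is possible, with
speed $\lambda:=r_B-r_A$, if $y$ is a root of
\[
Q(y):=y^2-(1+\lambda)y+r_A(3r_B-1).
\]
We have
\[
Q(0)=Q(1+\lambda)=r_A(3r_B-1),\qquad Q(1)=Q(\lambda)=r_B(3r_A-1).
\]
If $r_A>1/3$, then $\lambda<0$ and we take a root $y\in[1+\lambda,1)$. If
$r_A<1/3$, then $\lambda>0$ and we take a root $y\in[0,\lambda)$. By
reflection there is a state $\tilde\mu=(\tilde y,0,1-\tilde y)$ with the
analogous properties, where $\tilde\lambda:=r_C-r_A$. The jumps
$\tilde\mu|A$, $C|\tilde\mu$ and $r|\tilde\mu$ have speeds $-\tilde y$,
$1-\tilde y$ and $-\tilde\lambda$.

If $r_A>1/3$, open at the origin the fan
\[
r\,|\,\mu\,|\,B\,|\,C\,|\,\tilde\mu\,|\,r,\qquad\text{with speeds }\
\lambda\le y-1<0<1-\tilde y\le-\tilde\lambda .
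\]
At time $1/|\lambda+\tilde\lambda|$ its two outer jumps meet and the state
$r$ disappears. At that point open the fan $\tilde\mu\,|\,A\,|\,\mu$, with
speeds $-\tilde y<0<y$.

If $r_A<1/3$, open first the fan
\[
r\,|\,\tilde\mu\,|\,A\,|\,\mu\,|\,r,\qquad\text{with speeds }\
-\tilde\lambda<-\tilde y\le0\le y<\lambda .
\]
When its outer jumps meet, open there the fan
$\mu\,|\,B\,|\,C\,|\,\tilde\mu$, with speeds $y-1<0<1-\tilde y$.

In both cases the states now appear in the cyclic order
$A,\mu,B,C,\tilde\mu$. The pure regions do not shrink, while the regions
occupied by $\mu$ and $\tilde\mu$ shrink at unit rate. When one of them
vanishes, it is replaced by a jump at rest between pure states. Within
unit time we reach three pure domains in the order $A,B,C$. By
conservation of mass they form a translate of $\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:nuc}]
Let $k$ be the periodization of $\frac\beta2e^{-\beta|x|}$, so that $k>0$
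and $|k'|\le\beta k$. For $0\le t\le T_0/\beta$ set
\[
\rho_t:=k*\rho^0_{\beta t},\qquad j_t:=\beta\,k*f(\rho^0_{\beta t}),\qquad
\xi:=j+\rho'-\beta f(\rho).
\]
Then \eqref{path} holds, and $\rho$ and $\xi$ are continuous with
$\rho_a>0$. Since $|f_a|\le\rho_a$, we have $|\xi_a|\le3\beta\rho_a$. The
path is therefore regular, with $E_a=\xi_a/2\rho_a$, and
$\xi_a^2/\rho_a\le3\beta|\xi_a|$. The total variation of
$\rho^0_{\beta t}$ is bounded, so that
\[
\|\xi\|_{L^1}\le\beta\|k*f(\rho^0)-f(\rho^0)\|_{L^1}
+\beta\|f(\rho^0)-f(k*\rho^0)\|_{L^1}+\|\rho'\|_{L^1}\le C .
\]
The cost is thus at most $C\beta\cdot T_0/\beta=:K_0$. The final profile
is a translate of $k*\sigma$, and $\Phi_0(k*\sigma)\le C/\beta^2$ because
$\Phi_0(\tau_s\sigma)\le Cs^2$. Waiting first at $r$ for a time
$1-T_0/\beta$, which costs nothing, we obtain a path of duration one.
\end{proof}

\section{The order of the transition}

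\subsection*{Reduction to the first mode}
Let $\Delta(r)>0$. The cubic coefficient found below goes back to
\cite{CDE}, see also \cite{GD}; we give a short derivation. Set
\[
\kappa:=\sqrt{3\Delta(r)},\qquad c:=\sqrt{\frac{1+\kappa}{2\kappa}},\qquad
\gamma:=\frac{\bar z_0}{\kappa c},
\]
so that $c^2-|\gamma|^2=1$ and $c^2+|\gamma|^2=1/\kappa$. The flux in
\eqref{z} is proportional to the Hamiltonian vector field
$i\partial_{\bar z}H$, with $H=|z|^2-\frac13(z^3+\bar z^3)$. The
substitution $z-z_0=cw+\gamma\bar w$ preserves area, and up to affine
terms it gives
\[
H=\kappa|w|^2-\tfrac23\re\big(pw^3+3qw^2\bar w\big),\qquad
p:=c^3+\bar\gamma^3,\quad q:=c^2\gamma+c\bar\gamma^2 .
\]
By \eqref{zDL},
\begin{equation}\label{pq}
|p|^2-3|q|^2=\big(c^2+|\gamma|^2\big)^3
-6c^2|\gamma|^2\big(c^2+|\gamma|^2\big)-4\re(c\gamma)^3
=\frac{9\Lambda(r)}{\kappa^3}.
\end{equation}
Let $\hat\beta:=\beta/\beta_*(r)$. On $\mc M_r$ the Fourier coefficients of
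$w$ satisfy $w_0=0$ and
\begin{equation}\label{wn}
\dot w_n=4\pi^2n\Big[(\hat\beta-n)w_n-\frac{\hat\beta}\kappa\,\mc N_n\Big],
\qquad \mc N:=\bar p\bar w^2+qw^2+2\bar q|w|^2 .
\end{equation}
At $\hat\beta=1$ the mode $w_1$ is neutral and all the others are damped.

Fix $r^0$ with $\Delta(r^0)>0$ and let $\beta^0:=\beta_*(r^0)$. We apply
the center manifold theorem with parameters and symmetry
\cite[Ch.~6]{He}, \cite[Ch.~2, 3]{HI}. It gives a neighborhood $\mc U$ of
$w=0$ in $H^1$ and, for $(\beta,r)$ near $(\beta^0,r^0)$, a locally
invariant graph over $w_1$ which is translation invariant and of any
prescribed finite smoothness in all variables. The graph contains every
solution that stays in $\mc U$ for all $t\in\bb R$. The distance of any
solution from it decays exponentially as long as the solution stays in
$\mc U$. By translation invariance, the flow on the graph has the form
\begin{equation}\label{G}
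\dot w_1=w_1\,G(|w_1|^2),\qquad G(0)=4\pi^2(\hat\beta-1).
\end{equation}
At $\hat\beta=1$, the equations \eqref{wn} for $n=\pm2$ show that on the
graph
\[
w_2=-\frac{q\,w_1^2}{\kappa},\qquad
w_{-2}=\frac{\bar p\,\bar w_1^2}{3\kappa}
\]
up to higher order terms, while the remaining modes are $O(|w_1|^3)$. To
leading order $\mc N_1=2\bar p\,\bar w_1\bar w_{-2}+2\bar q\,w_2\bar w_1$.
In view of \eqref{pq},
\begin{equation}\label{G1}
G'(0)=-\frac{8\pi^2}{3\kappa^2}\big(|p|^2-3|q|^2\big)
=-\frac{24\pi^2\Lambda(r)}{\kappa^5}\qquad\text{at }\hat\beta=1 .
\end{equation}

\subsection*{First order transitions}

\begin{proof}[Proof of Theorem~\ref{t:2}, item (i)]
Suppose that $\bt(r)<\beta_*(r)$. There are $\beta_n\to\bt(r)$ and
$\rho^n\in\mc Z_{\beta_n,r}\setminus\{r\}$. By Lemma~\ref{l:gap},
$d(\rho^n,r)$ is bounded away from zero. By Lemma~\ref{l:Z}(i), any limit
point of $\rho^n$ is a nonconstant phase at $\bt(r)$.

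The remaining case is $\Lambda(r)<0$ and $\bt(r)=\beta_*(r)$, which is
finite by Theorem~\ref{t:1}. At this value of $\beta$, \eqref{G} and
\eqref{G1} show that small solutions on the center manifold converge to
$r$ as $t\to-\infty$. They give outgoing orbits, and Lemma~\ref{l:out}
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
The first assertion follows from Lemma~\ref{l:Z}(i) and
Theorem~\ref{t:1}(iii). Let $\delta$ be given by Lemma~\ref{l:gap} for
$\mc K=[0,\beta]\times\{r\}$. The ball $\{d(\cdot,r)\le\delta\}$ is
disjoint from $\mc Z_{\beta,r}$, so by \eqref{ub} its stationary
probability vanishes. It is also a trap, say of depth $K$ and period $T$.
By Lemma~\ref{l:flux}(i), the process started in the ball is in it at
time $T\lfloor e^{KN/2}\rfloor$ with probability tending to one. This
proves (i).

The probability $\nu_N^{\tilde\beta,r_N}(d(\pi_N,r)\le\delta)$ is
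continuous in $\tilde\beta$. It tends to $1$ for $\tilde\beta=0$ and to
$0$ for $\tilde\beta=\beta$, so for large $N$ it equals $1/2$ at some
$\beta_N\in[0,\beta]$. By Lemma~\ref{l:gap} and \eqref{ub}, the
probability of $\{\epsilon\le d(\pi_N,r)\le\delta\}$ vanishes uniformly in
$\tilde\beta\in[0,\beta]$. This proves (ii).
\end{proof}

\subsection*{Second order transitions}

\begin{proof}[Proof of Theorem~\ref{t:2}, items (ii) and (iii)]
We have $\Lambda(\bar r)=1/9$ and $\beta_*(\bar r)=\bc$, so
$\bar r\in\mc R$ by Theorem~\ref{t:1}. Let now $r^0\in\mc R$. By item (i),
$\mc Z_{\beta,r^0}=\{r^0\}$ for all $\beta\le\beta^0=\beta_*(r^0)$. By
\eqref{G1} we may assume that $\re G'<0$ on the part of the center
manifold under consideration.

By Lemma~\ref{l:Z} and smoothing, there is $\epsilon>0$ such that for
$|\beta-\beta^0|\le\epsilon$ and $r$ close to $r^0$ the set
$\mc Z_{\beta,r}$ is contained in $\mc U$. It is a union of complete
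orbits, hence it lies in the center manifold. At a point of
$\mc Z_{\beta,r}$ where $|w_1|$ is maximal, the time derivative of
$|w_1|^2$ vanishes. Therefore
\begin{equation}\label{max}
|w_1|^2\,\re G(|w_1|^2)=0\qquad\text{at such a point.}
\end{equation}
If $\beta\le\beta_*(r)$ this forces $w_1=0$, that is
$\mc Z_{\beta,r}=\{r\}$. For $\beta\le\beta^0-\epsilon$ and $r$ close to
$r^0$ the same conclusion follows from Lemma~\ref{l:Z}(i), compactness,
and Lemma~\ref{l:gap}. Together with Theorem~\ref{t:1}(ii), this shows
that for $r$ near $r^0$ we have $\mc Z_{\beta,r}=\{r\}$ exactly when
$\beta\le\beta_*(r)$. In particular $\mc R$ is open.

Let next $\beta_*(r)<\beta\le\beta^0+\epsilon$. If $\epsilon$ is small,
$\re G$ has a unique zero $\alpha^2>0$, and by \eqref{max}
$|w_1|\le\alpha$ on $\mc Z_{\beta,r}$. The circle $\mc C:=\{|w_1|=\alpha\}$
in the center manifold consists of the translates of one profile
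$\rho^*$. It is exponentially stable for \eqref{G}, and the manifold is
exponentially attracting. Hence $\mc C$ attracts uniformly one of its
neighborhoods in $H^1$, and by smoothing also one of its neighborhoods in
$\mc M_r$. For small $\ell$, the set $\{d(\cdot,\mc C)\le\ell\}$ is thus a
trap which does not contain $r$.

The orbits with $0<|w_1|<\alpha$ are outgoing and converge to $\mc C$. By
Lemma~\ref{l:out}, $r\notin\mc Z_{\beta,r}$. These orbits do not meet
$\mc Z_{\beta,r}$ either, because it is a closed union of complete orbits
and would then contain $r$. So $\mc Z_{\beta,r}\subset\mc C$, and equality
holds by translation invariance. As in \cite{BCP}, every limit point of
the law of $\pi_N$ is translation invariant; being supported on $\mc C$,
it is the uniform measure on $\mc C$.

The solution starting from $\rho^*$ stays on $\mc C$, so it has the form
$\rho^*(x-\lambda t)$. We exclude $\lambda\ne0$ by a known argument, see
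\cite{BB}. The profile $\rho^*$ is a closed orbit of the planar system
$\rho'=\beta f(\rho)-\lambda\rho+\mathrm{const}$, whose divergence is
$-2\lambda$. The area it encloses is preserved, so $\lambda=0$.

By \eqref{G} and \eqref{G1},
$\alpha^2\sim\kappa^5(\hat\beta-1)/6\Lambda(r)$ as $\hat\beta\downarrow1$.
Since
\[
\|\rho^*-r\|_{L^2}^2=\frac23\int|z-z_0|^2\sim\frac{2\alpha^2}{3\kappa},
\]
we obtain \eqref{amp}. This proves (ii).

To prove (iii), take $r^0=\bar r$. The range
$\beta_*(r)<\beta\le\bc+\epsilon$ has just been treated. For
$\beta\in[\bc+\epsilon,\bar\beta]$ we have
$\mc I_{\beta,\bar r}(\bar r)>0$ by Theorem~\ref{t:1}(iii). By lower
semicontinuity and compactness, $\mc I_{\beta,r}(r)>0$ on this interval
for all $r$ close to $\bar r$.
\end{proof}

\appendix
\section{Dynamical large deviations estimates}\label{s:a}

We prove Proposition~\ref{p:ld} by the method of Kipnis, Olla and Varadhan
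\cite{KOV}, which was extended to several species in \cite{CRW}. Only
results on the one species symmetric exclusion process are needed. Given
a field $E$ as in the definition of a regular path, consider the process
in which a pair $(a,b)$ at $(x,x+1)$ is exchanged at rate
\begin{equation}\label{tilt}
N^2\exp\Big\{\frac1N\Big[\frac{\beta_N}2M_{ab}
+(E_a-E_b)\big(t,\tfrac xN\big)\Big]\Big\}.
\end{equation}
Let $\bb P^E_N$ be its law, with an arbitrary initial distribution. By
splitting the time interval we may assume that $E$ is continuous.

Write $\pi^\epsilon$ for the average of $\pi$ over intervals of length
$2\epsilon$. For $a\ne b$ and a continuous $\phi$ let
\[
W^\epsilon_N:=\int_0^T\!dt\,\frac1N\sum_x\phi\big(t,\tfrac xN\big)
\Big[\eta_a(x)\eta_b(x+1)+\eta_b(x)\eta_a(x+1)
-2\big(\pi^\epsilon_a\pi^\epsilon_b\big)\big(t,\tfrac xN\big)\Big].
\]

\begin{lemma}\label{l:se}
For every $\delta>0$,
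\begin{align}
&\lim_{\epsilon\downarrow0}\varlimsup_{N\to\infty}\frac1N\log
\bb P_N^E\big(|W_N^\epsilon|>\delta\big)=-\infty,\label{se}\\
&\lim_{\epsilon\downarrow0}\varlimsup_{N\to\infty}\frac1N\log
\bb P_N^E\Big(\sup_{|t-s|\le\epsilon}d(\pi_t,\pi_s)>\delta\Big)=-\infty .
\label{et}
\end{align}
\end{lemma}

\begin{proof}
Consider first $\beta_N=0$, $E=0$ and the uniform initial distribution on
$\{A,B,C\}^{\bb Z_N}$. Each of $\eta_a$, $\eta_b$ and $\eta_a+\eta_b$ is
then a stationary symmetric simple exclusion process. For such a process
$\eta$, the analog of \eqref{et} holds, and so does the analog of
\eqref{se} for the replacement of $\eta(x)\eta(x+1)$ by the square of the
local density \cite{KOV}, \cite[Thm.~10.3.1 and \S10.4]{KL}. By
polarization, the function of $\zeta$ appearing in $W_N^\epsilon$ is a
linear combination of three such products. This proves the lemma in the
special case.

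In general, the initial density with respect to the uniform measure is at
most $3^N$ and the rates \eqref{tilt} are $N^2(1+O(1/N))$. By Girsanov's
formula, the density of $\bb P_N^E$ with respect to the previous law has
second moment at most $e^{CN}$. Schwarz's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ld}]
We prove (i) for $\bb P_N^E$, with $\beta f$ replaced by
$\beta f+2\chi E$ in \eqref{path}. The conditional laws $\bb Q_N$ are
bounded by $e^{(K+o(1))N}\,\bb P_N^E$. By \eqref{et} they are tight and
their limit points are concentrated on continuous trajectories.

For a smooth $H\colon[0,T]\times\bb T\to\bb R^3$ let $e^{NJ_N}$ be the
value at time $T$ of the mean one exponential martingale associated with
$N\int\pi_t\cdot H_t$. By Chebyshev's inequality,
$\bb Q_N(J_N>K+\delta)\to0$ for every $\delta>0$. A Taylor expansion
gives, uniformly in the trajectory,
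\begin{multline*}
J_N=\int\pi_T\cdot H_T-\int\pi_0\cdot H_0
-\iint\pi\cdot(\partial_tH+H'')+o(1)\\
-\int_0^T\!\frac{dt}N\sum_{x,a,b}\eta_a(x)\eta_b(x+1)
\Big[\frac\beta2M_{ab}+E_a-E_b+\frac{H_a'-H_b'}2\Big](H_a'-H_b').
\end{multline*}
The coefficient of $\eta_a(x)\eta_b(x+1)$ is symmetric in $a,b$ and
vanishes for $a=b$. By \eqref{se} we may therefore replace this product by
$\pi_a^\epsilon\pi_b^\epsilon$, which makes the right hand side a
continuous function of the trajectory. Let $N\to\infty$, then
$\epsilon\to0$ and $\delta\to0$, and let $H$ range over a countable dense
set. Under any limit law, almost surely and for all $H$,
\begin{multline*}
\int\rho_T\cdot H_T-\int\rho_0\cdot H_0
-\iint\Big\{\rho\cdot(\partial_tH+H'')
+\big[\beta f(\rho)+2\chi(\rho)E\big]\cdot H'\Big\}\\
\le K+\iint H'\cdot\chi(\rho)H' .
\end{multline*}
By scaling $H$ and by the Riesz representation theorem, the left hand side
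equals $2\iint H'\cdot\chi(\rho)F$ for some $F$ with
$\iint F\cdot\chi(\rho)F\le K$. This is the claim, with
$\xi=2\chi(\rho)F$.

To prove (ii), let $E$ be the field of the given path and start
$\bb P_N^E$ from $\zeta_N$. By the above with $K=0$ and by uniqueness, the
empirical density converges to $\rho$, so that
$\bb P_N^E(\pi_T\in\mc O)\to1$. The relative entropy of $\bb P_N^E$ with
respect to $\bb P_{\zeta_N}$ is
\[
\mathrm{Ent}_N=\bb E_N^E\int_0^T\!dt\sum_{x,a,b}\eta_a(x)\eta_b(x+1)\,
\frac{(E_a-E_b)^2}2+O(1).
\]
By \eqref{se}, $\mathrm{Ent}_N/N\to\iint E\cdot\chi(\rho)E=\mc A$. The
entropy inequality
\[
\log\bb P_{\zeta_N}(\pi_T\in\mc O)\ge
-\frac{\mathrm{Ent}_N+\log2}{\bb P_N^E(\pi_T\in\mc O)}
\]
completes the proof.
\end{proof}

\end{document}
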